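\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\s}{\mathfrak s}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\SW}{\mathit{SW}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}
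\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Jac}{Jac}

\title{\itshape Instantons, excision and Castelnuovo's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an excision theorem for bubbling in the $SO(3)$ monopole
equations. From it we deduce Witten's formula for $4$-manifolds of
simple type with $c_1^2\ge\chi_h-3$ and arbitrary first Betti number.
Applications include Castelnuovo's inequality $b_1\le b_++1$ for minimal
symplectic $4$-manifolds with one basic class up to sign, and the
existence of flat $SO(3)$ connections when equality holds.
\end{abstract}

\tableofcontents

\section{Introduction}

Castelnuovo's inequality says that a compact K\"ahler surface which is
not ruled has non-negative holomorphic Euler characteristic. This is a
statement about topology, because the number in question is
\[
        \chi_h=\tfrac14(\chi+\sigma)=\tfrac12(1-b_1+b_+).
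\]
The classical proof uses holomorphic $1$-forms. For symplectic
$4$-manifolds the inequality is a close relative of Gompf's question
whether $\chi\ge0$ \cite{Gompf}. It is known when $b_+=1$ \cite{Liu} and
when the canonical class is torsion \cite{Bauer-CY,Li}, and there are
weaker bounds in general \cite{Kotschick}.

We shall derive inequalities of this kind from the fact that an
instanton has non-negative energy. Our starting point is a remark at the
end of Kronheimer and Mrowka's paper \cite{KM-excision}, developed by
Sivek \cite{Sivek}: by Floer's excision theorem, a symplectic
$4$-manifold has non-zero Donaldson invariants of large degree. An
invariant of degree $\delta$ counts instantons of charge
$(\delta+3\chi_h)/4$, so to bound $\chi_h$ one needs non-zero invariants
of \emph{small} degree. We find them through the comparison with
Seiberg--Witten theory which \cite{KM-excision} was able to avoid.
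Theorem~\ref{thm:Witten} establishes Witten's formula \cite{Witten},
\[
   D^w_X\bigl((1+\tfrac x2)e^h\bigr)
   =\pm\,2^{2+c_1^2-\chi_h}\,e^{h^2/2}
   \sum_K(-1)^{(w^2+w\cdot K)/2}\SW(K)\,e^{K\cdot h},
\]
for every closed $4$-manifold of Seiberg--Witten simple type with
$b_+\ge2$ and $c_1^2\ge\chi_h-3$, whatever its fundamental group.

It follows that the sum on the right vanishes at $h=0$ to order at least
$-3\chi_h-2$, for every $w$. The consequences are drawn in
section~\ref{sec:geography}. Let $X$ be minimal and symplectic, with
$b_+\ge2$ and canonical class $K_X$. We show that \emph{$X$ satisfies
Castelnuovo's inequality if its only basic classes are $\pm K_X$}, as is
the case for minimal surfaces of general type. The same holds if no
other basic class is congruent to $K_X$ modulo $4$. With no hypothesis
on the basic classes, we obtain
\[
        b_1\le b_++1+\tfrac13(K_X\cdot[\omega]+4)
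\]
for every integral symplectic form $\omega$. When $\chi_h=0$ the same
argument produces representations of $\pi_1(X)$ in $SO(3)$. This is a
$4$-dimensional counterpart of the way non-vanishing theorems lead to
Property~P in \cite{KM-excision}.

The approach to Witten's formula through $SO(3)$ monopoles is due to
Pidstrigach and Tyurin \cite{PT}. Feehan and Leness carried it out for
$b_1=0$, subject to a hypothesis about gluing maps
\cite{FL-memoir,FL-many,FL-SCST,FL-Witten}. For projective surfaces the
formula was proved by G\"ottsche, Nakajima and Yoshioka \cite{GNY},
using work of Mochizuki \cite{Mochizuki}. The difficulty is to
understand what a Seiberg--Witten solution contributes when it occurs
together with $\ell$ bubbles. We do not describe a neighborhood of such
a point, and we use no gluing theorem for $SO(3)$ monopoles. Instead we
show that the contribution is unchanged when two $4$-manifolds are cut
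along a common hypersurface and reglued crosswise
(Theorem~\ref{thm:excision}). Where there is no bubble, a regluing can
be performed continuously by rotating the sheets, as in the excision
principle for indices \cite[section~7.1]{DK} and in Bauer's connected
sum theorem \cite{Bauer-II}. The new point is that, among $\ell+1$
parallel copies of the hypersurface, one is always free of bubbles, and
that this is enough. The resulting product formula is a smooth analogue
of the universality theorem for Hilbert schemes \cite{EGL}. Equivariant
localization was applied to a related problem by Chen \cite{Chen}, and
the idea of fixing the universal coefficients by comparison with the
examples of Fintushel and Stern is taken from \cite{FL-many}.

We have not proved Castelnuovo's inequality for all symplectic
$4$-manifolds. Our argument does not exclude cancellation among many
basic classes that are congruent modulo $4$. We return to this in
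section~\ref{subsec:questions}.

\section{Background on instantons and monopoles}

\subsection{The invariants recalled}

Let $X$ be a closed, connected, oriented $4$-manifold with a homology
orientation. We suppose that $b_+\ge2$ and that $\chi_h$ is an integer,
and we write
\[
        c_1^2=2\chi+3\sigma,\qquad c=\chi_h-c_1^2 .
\]
We identify $H_2(X)$ with $H^2(X)$, and we write $x$ for the class of a
point.

For $w\in H^2(X;\Z)$ and $\delta\equiv-w^2-3\chi_h\pmod4$, the Donaldson
invariant $D^w_X(h^{\delta-2m}x^m)$ is defined as in
\cite{KM-structure}. It uses the $2\delta$-dimensional moduli space of
anti-self-dual connections belonging to a $U(2)$ bundle $E$ with
$c_1(E)=w$ and with charge
\begin{equation}\label{eq:charge}
        \kappa=c_2(E)-\tfrac14w^2=\tfrac14(\delta+3\chi_h).
\end{equation}
Call $w$ \emph{good} if it is odd on an embedded $2$-sphere, so that
there are no flat connections. If $\tilde X$ is the blow-up of $X$ and
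$e$ is the exceptional class, then
\begin{equation}\label{eq:blowup}
  D^w_{\tilde X}(z)=D^w_X(z),\qquad
  D^{w+e}_{\tilde X}(ze)=\pm D^w_X(z),\qquad
  D^{w+e}_{\tilde X}(ze^3)=\mp D^w_X(zx),
\end{equation}
with a universal sign \cite{KM-structure,FS-blowup}. These formulae are
local near the sphere and do not involve $\pi_1(X)$. The second is the
definition of $D^w_X$ when $w$ is not good.

We orient moduli spaces as in \cite{Donaldson-orient}. At a split
connection on $\C\oplus L$ with $c_1(L)=w$, the determinant line of
$d^*\oplus d^+$ is oriented by the homology orientation and the complex
structure of $L$. Other values of $c_2$ are reached by adding
instantons. Replacing $w$ by $w'\equiv w\pmod 2$ multiplies the
orientation by $(-1)^{(w-w')^2/4}$.

The Seiberg--Witten moduli space $M_\s$ of a spin$^c$ structure with
first Chern class $K$ has dimension $(K^2-c_1^2)/4$. The universal line
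bundle on $M_\s\times X$ defines a map from $M_\s$ to
$\Jac(X)\times\CP^\infty$. We say that $X$ has \emph{simple type} if the
image of $[M_\s]$ in rational homology is zero whenever $\dim M_\s>0$.
For $K$ in $H^2(X;\Z)/\text{torsion}$, we then write $\SW(K)$ for the
total signed count of the zero-dimensional $M_\s$ with Chern class $K$,
and we call $K$ \emph{basic} if $\SW(K)\ne0$. We have
$\SW(-K)=(-1)^{\chi_h}\SW(K)$. If $X$ has simple type then so does
$\tilde X$, with basic classes $K\pm e$ and $\SW(K\pm e)=\SW(K)$; see
\cite{OS} for the case $b_1>0$. We set
\[
   S^w_X(h)=\sum_K(-1)^{(w^2+w\cdot K)/2}\,\SW(K)\,e^{K\cdot h}.
\]

\subsection{$SO(3)$ monopoles}\label{subsec:monopoles}

Let $W$ be a spin$^c$ structure, let $E$ be as above, and put
$\Lambda=c_1(W^+)+w$. Fix connections on $W$ and on $\det E$. The
$SO(3)$ monopole equations, for a connection $A$ on $E$ with the given
determinant and a section $\Phi$ of $W^+\otimes E$, are
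\begin{equation}\label{eq:monopole}
   (F_A^+)_0=\tau\rho^{-1}(\Phi\Phi^*)_{00},\qquad
   (D_A+\rho(\vartheta))\Phi=0 .
\end{equation}
Here $\rho$ is Clifford multiplication and the subscripts denote
trace-free parts. The parameter $\vartheta$ is a complex $1$-form, and
$\tau$ is an automorphism of $\Lambda^+$ which is close enough to the
identity that the quartic term in the Weitzenb\"ock formula is
non-negative. Write $\cM_\kappa$ for the moduli space and
\[
        \bar\cM=\coprod_{j\ge0}\cM_{\kappa-j}\times\Sym^jX
\]
for the space of ideal solutions, with the Uhlenbeck topology. Scalar
multiplication on $\Phi$ gives an action of the circle $T=U(1)/\pm1$.
The complex index of $D_A$ is
\[
        n=\tfrac14(\Lambda^2+4\chi_h+c-\delta).
\]
We use the following results of Feehan--Leness, Feehan and Teleman. They
do not depend on gluing theory.

\begin{proposition}[\cite{FL-I,FL-links,Feehan,Teleman}]\label{prop:FL}
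If $w$ is good, then for a generic metric and generic $\tau$ and
$\vartheta$ the following hold.
\begin{enumerate}
\item The space $\bar\cM$ is compact.
\item The fixed set of $T$ is the disjoint union of the space
$\bar M^{\mathrm{asd}}$ of ideal anti-self-dual connections, all of
which are irreducible and regular, and finitely many spaces
\[
  F_\s=M_\s\times\Sym^\ell X,\qquad \ell=\kappa+\tfrac14(\Lambda-K)^2\ge0 .
\]
A point of $M_\s$ is a solution on a split bundle $L_1\oplus L_2$ with
$\Phi$ a non-zero section of $W^+\otimes L_1$, and $\s=W\otimes L_1$.
Each $M_\s$ is regular as a Seiberg--Witten moduli space and computes
the invariants of $\s$.
\item Away from the fixed set the action is free, and $\cM_{\kappa-j}$
is regular, of dimension $2\delta+2n-6j$.\qed
\end{enumerate}
\end{proposition}

\subsection{Integration on singular spaces}

We use Alexander--Spanier cohomology with rational coefficients. By a
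\emph{$d$-cycle} we mean a locally compact, separable metric space $N$
partitioned into countably many smooth manifolds, called strata, with
the following property: the strata of dimension $d$ form an oriented
open subset $N^\circ$, and the others have dimension at most $d-2$.
Nothing is assumed about how the strata fit together. By the countable
sum theorem $N\setminus N^\circ$ has covering dimension at most $d-2$,
so $H^d_c(N)=H^d_c(N^\circ)$. Thus $N$ has a fundamental class in
Borel--Moore homology, and this class is determined by its restriction
to $N^\circ$.

Suppose that $T$ acts on $N$, preserving the strata, and freely away
from the fixed set $F$. Write $H^*(BT)=\Q[t]$. Integration over the
cycles $N\times_TS^{2m+1}$ defines a map $H^*_{T,c}(N)\to\Q[t]$. The
groups $H^*_{T,c}(N\setminus F)$ vanish in large degrees, so restriction
to $F$ becomes an isomorphism when $t$ is inverted. We obtain
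\[
        \int_N:H^*_c(F)[t,t^{-1}]\to\Q[t,t^{-1}].
\]
This map depends only on a neighborhood of $F$, and it is multiplicative
for products.

If we know only that $N\setminus F$ is a $d$-cycle, there is still a
\emph{residue}. It is the composite
\[
   \res_N:H^{d-2}_{T,c}(F)\longrightarrow
   H^{d-1}_c\bigl((N\setminus F)/T\bigr)\longrightarrow\Q
\]
of the coboundary map and integration, with the sign chosen so that
$\res_\C1=1$. Proposition~\ref{prop:FL} puts $\bar\cM$ in this
situation.

\begin{lemma}\label{lem:integration}
\begin{enumerate}
\item If $N$ is compact, then $\res_N$ vanishes on classes restricted
from $N$.
\item Let $f$ be an equivariant map from $N$ to a $T$-manifold $P$, and
let $P'\subset P$ be a closed, invariant, co-oriented submanifold with
Thom class $\Theta$. Suppose that on each stratum $f$ is smooth and
transverse to $P'$, and set $N'=f^{-1}(P')$. Then
$\int_{N'}\alpha=\int_N\alpha\,f^*\Theta$. The same formula holds for
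residues, and there transversality is needed only away from $F$.
\item If $N$ is a cycle, then $\res_N\alpha$ is the coefficient of
$t^{-1}$ in $\int_N\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is exactness. For the second, $[N]\cap f^*\Theta$ and
$[N']$ agree on the top stratum of $N'$, so they are equal. For the
third, choose $m$ and $\beta\in H^*_{T,c}(N)$ with
$\beta|_F=t^{m+1}\alpha$. The coefficient in question is the integral of
$\beta$ over $N\times_TS^{2m+1}$. Stokes' theorem on
$\bigl((N\times D^{2m+2})\setminus(F\times0)\bigr)/T$ identifies this
with the residue of $t^{m+1}\alpha$ on $N\times\C^{m+1}$. By the second
part, that residue is $\res_N\alpha$.
\end{proof}

\section{Bubbles on a reducible background}\label{sec:local}

In this section and the next, $X$ is any closed oriented $4$-manifold.
It may be disconnected, and there is no condition on its Betti numbers.

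\subsection{The setup}

A \emph{datum} is a quadruple $\fX=(X,W,L,H)$, where $W$ is a spin$^c$
structure and $L$ and $H$ are hermitian line bundles. We write $K$, $L$
and $h$ for the first Chern classes of $W^+$, $L$ and $H$.

Let $B$ be a closed oriented manifold, and let $\cU\to B\times X$ be a
line bundle which is trivial on each $\{b\}\times X$. Put
$W_b=W\otimes\cU_b$ and $L_b=L\otimes\cU_b^{-2}$. A \emph{background}
consists of the following, depending smoothly on $b$: a metric,
parameters $\tau$ and $\vartheta$ as in \eqref{eq:monopole}, connections
on $W_b$ and $L_b$, and a section $\Phi_b$ of $W^+_b$. No equation is
imposed on a background.

A \emph{configuration of level $k$} over $b$ is a quadruple
$\gamma=(E,A,\Phi,g)$. Here $E$ is a $U(2)$ bundle with $\det E=L_b$ and
$c_2(E)[X]=k$, the connection $A$ induces the given connection on $L_b$,
and $\Phi$ is a section of $W_b^+\otimes E$. The extra field $g$ is a
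section of $E$ which is not identically zero on any component of $X$. It
will take the place of a choice of gauge, in a way that survives
bubbling. We take $A$ and $\Phi$ of class $L^p_1$ and $g$ of class
$L^p_2$, with $p>4$. The determinant-$1$ gauge group acts freely on
configurations. The background itself gives a configuration $\gamma_b$
of level $0$, with the split connection on
\[
   E_0=\C\oplus L_b,\qquad \Phi=(\Phi_b,0),\qquad g=e_1=(1,0).
\]
Define
\[
   \cF(\gamma)=\Bigl((F_A^+)_0-\tau\rho^{-1}(\Phi\Phi^*)_{00},\;
   (D_A+\rho(\vartheta))\Phi,\;\nabla_A^*\nabla_Ag\Bigr).
\]

There is a unique bundle map $\hat g:E_0\to E$ which sends $e_1$ to $g$
and is, at each point, $|g|$ times an isometry of determinant $1$. It is
real-linear in $g$. For a section $\zeta=(\eta,\psi,\xi)$ of
\[
  \mathcal E_b=\bigl(\Lambda^+\otimes\mathfrak{su}(E_0)\bigr)\oplus
  (W_b^-\otimes E_0)\oplus E_0 ,
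\]
we write $\hat g\cdot\zeta=(\hat g\eta\hat g^*,\hat g\psi,\hat g\xi)$.

Put $\Psi=(\Phi,g)$. Apply the hermitian pairing $E\otimes\bar E\to\C$
and the skew pairing $E\otimes E\to L_b$ to each of the pairs
$(\Psi,\Psi)$ and $(\nabla_A\Psi,\Psi)$. The result is a gauge-invariant
section $o(\gamma)$ of a bundle which does not depend on $E$. We regard
it as an element of the Hilbert space $\cH_b$ of sections of class
$L^2_{-1}$.

The circle $T$ acts on gauge-equivalence classes through scalar
multiplication on $\Psi$. It acts on $\cH_b$ with weight $0$ on the
hermitian pairings and weight $1$ on the skew ones. It acts on
$\mathcal E_b$ through its weight-$1$ action on $L_b$.

\begin{definition}
A \emph{model} consists of a background, a finite-dimensional
representation $V$ of $T$ with weights $0$ and $1$, and a smooth
equivariant map $\zeta(b,v,o)\in C^0(\mathcal E_b)$. This map is defined
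for $(v,o)\in V\oplus\cH_b$ near $(0,o(\gamma_b))$. The equation of the
model is
\begin{equation}\label{eq:model}
        \cF(\gamma)=\hat g\cdot\zeta\bigl(b,v,o(\gamma)\bigr).
\end{equation}
We require, for each $b$, that $(v,\gamma)=(0,\gamma_b)$ is a solution
at which the linearization in $(v,\gamma)$ is surjective.
\end{definition}

We always shrink the domain of $\zeta$ so that it is bounded, $\zeta$ is
bounded on it, and $\int|g|^2$ is bounded below on each component.
Modulo gauge, \eqref{eq:model} is Fredholm. Up to compact terms its
linearization is the sum of $d_A^*\oplus d_A^+$, the Dirac operator and
a Laplacian. The index at level $k$ therefore exceeds the index at level
$0$ by $8k-2k=6k$. Every background belongs to a model: take
\begin{equation}\label{eq:standard-model}
        \zeta=\cF(\gamma_b)+j_b(v),
\end{equation}
where $j_b$ is linear and maps $V$ onto the cokernel for each $b$.

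Let $M_k$ be the moduli space of solutions $(b,v,\gamma)$ of level $k$.
Near $B$ the space $M_0$ is a manifold, and its fixed set $M_0^T$ is an
open disk bundle over $B$. Put
\[
   \bar M_\ell=\coprod_{k\le\ell}M_k\times\Sym^{\ell-k}X,\qquad
   F_\ell=M_0^T\times\Sym^\ell X .
\]
Only a small invariant neighborhood of $B\times\Sym^\ell X$ will matter,
and we pass to such neighborhoods without changing notation.

\subsection{Compactness and transversality}

\begin{lemma}\label{lem:compact}
Consider a sequence of solutions of \eqref{eq:model} of a fixed level,
with $(b,v,o)$ in a closed subset of $V\oplus\cH$ lying in the domain of
$\zeta$. A subsequence converges in the Uhlenbeck sense to an ideal
solution. That is, after gauge transformations it converges in norm on
compact sets disjoint from finitely many points, and the measures
$|F_A|^2$ converge, with the usual atoms at those points. Furthermore,
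$o(\gamma)$ converges in $\cH$.
\end{lemma}

\begin{proof}
The bound on $o$ bounds $\Psi$ in $L^2$. We have
$|\nabla_A^*\nabla_Ag|\le C|g|$, so $\Delta|g|\le C|g|$. Hence $g$ is
bounded in $L^\infty$, and $\nabla_Ag$ is bounded in $L^2$. It follows
that $|D_A\Phi|\le C(1+|\Phi|)$. Pair the Weitzenb\"ock formula with
$\varphi\Phi$, for a function $\varphi\ge0$, and discard the
non-negative quartic term. For $f=1+|\Phi|^2$ this gives
\[
   \int\varphi|\nabla_A\Phi|^2+\tfrac12\int\langle d\varphi,df\rangle
   \le\int\bigl(C\varphi+\langle d\varphi,\beta\rangle\bigr)f ,
\]
where $\beta$ is a uniformly bounded $1$-form. Taking $\varphi=1$ bounds
$\nabla_A\Phi$ in $L^2$. The local maximum estimate for weak
subsolutions \cite[Theorem~8.17]{GT} bounds $\Phi$ in $L^\infty$.

So $F_A^+$ is bounded in $L^\infty$, and $F_A$ is bounded in $L^2$ by
the Chern--Weil formula. These are the hypotheses under which one proves
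Uhlenbeck compactness for the anti-self-duality equation with a bounded
perturbation \cite[section~3]{Kronheimer}; see also
\cite[section~4.4]{DK}. We obtain weak convergence away from finitely
many points, at each of which a positive integer amount of charge is
lost. The limit connection extends across these points \cite{Uhlenbeck}.
So does $\Psi$, because it is bounded and has finite energy.

The sections $o(\gamma)$ are bounded in $L^2$ and converge weakly away
from the points. They therefore converge strongly in $L^2_{-1}$. Thus
$\zeta$ converges in $C^0$, the limit solves \eqref{eq:model}, and
elliptic estimates improve the convergence as stated.
\end{proof}

As for instantons \cite[section~4.4]{DK}, this makes $\bar M_\ell$ a
locally compact, separable, metrizable space on which $(b,v,o)$ is
continuous.

\begin{lemma}\label{lem:free}
Near $B\times\Sym^\ell X$, only levels $0\le k\le\ell$ occur in
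$\bar M_\ell$. If $k>0$, then $o(\gamma)$ is not fixed by $T$.
\end{lemma}

\begin{proof}
The first assertion holds because charge can only be lost in a limit.
For the second, note first that $g$ is non-zero almost everywhere. This
follows from the inequality $|\nabla_A^*\nabla_Ag|\le C|g|$ and unique
continuation \cite{Aronszajn,dFG}. If $o(\gamma)$ is fixed, then
$g\wedge\nabla_Ag=0$. So the line spanned by $g$ is parallel, and the
components of $F_A$ commute with each other almost everywhere.

Suppose that a sequence of such solutions of positive level converged to
$\gamma_b$. There would be a bubble. Rescaling would give a non-flat
anti-self-dual connection of finite energy on $\R^4$, with curvature of
the form $\omega\otimes\xi$ and $|\xi|=1$ wherever it is non-zero. A
non-zero anti-self-dual form is non-degenerate, so the Bianchi identity
makes $\xi$ parallel. The connection is then reducible
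\cite[Lemma~4.3.21]{DK}. This is impossible, because $\R^4$ has no
non-zero $L^2$ harmonic $2$-forms.
\end{proof}

Call a model \emph{regular}, for a given $\ell$, if every solution
occurring in $\bar M_\ell$ near $B\times\Sym^\ell X$ is regular. Then
$M_k\times\Sym^{\ell-k}X$ has codimension $2(\ell-k)$, so $\bar M_\ell$
is a cycle with fixed set $F_\ell$. To orient it, we use the rule of
section~2.1 with $w=L$, the complex orientation for the Dirac operator,
and a deformation of the Laplacian to a positive operator. The
orientation of $M_\ell$ relative to that of $M_0$ involves no choices.

\begin{lemma}\label{lem:transverse}
Let $\mathcal C\subset V\oplus\cH$ be a closed invariant set containing
the fixed set. Suppose that the solutions of positive level which lie
over $\mathcal C$ and occur near $B\times\Sym^\ell X$ are regular. Then
the model can be made regular by adding to $\zeta$ a term which vanishes
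to infinite order along $\mathcal C$.
\end{lemma}

\begin{proof}
Outside $\mathcal C$ the action of $T$ is free. An equivariant bump
function supported there can therefore take any prescribed value at a
given point. Choose a countable family of such functions whose values
span a dense subspace at each point outside $\mathcal C$, and form a
Banach space of rapidly convergent linear combinations. Since $g\ne0$
almost everywhere, the resulting variations $\hat g\cdot\zeta$ are dense
in $L^p$. The Sard--Smale theorem makes all solutions outside
$\mathcal C$ regular. Solutions of level $0$ near $B$ are regular
because surjectivity is an open condition.
\end{proof}

By Lemma~\ref{lem:free}, the hypothesis is vacuous when $\mathcal C$ is
the fixed set. So regular models exist.

\subsection{The definition}

Let $h_\ell\in H^2(\Sym^\ell X)$ be the class whose pull-back to
$X^\ell$ is the sum of the $\ell$ copies of $h$.

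\begin{definition}\label{def:Z}
For a regular model, let $Z_\ell\in H^*(B)[t,t^{-1}]$ be the class such
that
\[
   \int_{\bar M_\ell}\beta\,e^{h_\ell}=\int_{M_0}\beta\,Z_\ell
   \qquad\text{for all }\beta\in H^*_c(M_0^T).
\]
\end{definition}

There is exactly one such class, by Poincar\'e duality on $M_0^T$ and
the invertibility of the equivariant Euler class of its normal bundle.
Clearly $Z_0=1$.

\begin{proposition}\label{prop:independence}
The class $Z_\ell$ depends only on $\fX$ and $\cU$, not on the
background or the model. It is natural for smooth maps $B'\to B$.
\end{proposition}

\begin{proof}
Say that one model is a \emph{slice} of another if it is obtained by
requiring $(b,v)$ to lie in an invariant submanifold. If the slice is
regular, then by Lemma~\ref{lem:transverse} the larger model can be made
regular without changing the slice. The slice is then cut out
transversely in every stratum. Applying Lemma~\ref{lem:integration}(2)
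to both $\bar M_\ell$ and $M_0$, we see that $Z_\ell$ for the slice is
the restriction of $Z_\ell$ for the larger model.

Now let $(V_1,\zeta_1)$ and $(V_2,\zeta_2)$ be regular models over $B$.
Join their backgrounds by a background over $B\times S^1$ which is
independent of $\theta\in S^1$ near two points $\theta_1$ and
$\theta_2$. Let $\varphi_i$ be a cut-off function which is supported
near $\theta_i$ and equals $1$ at $\theta_i$. Put
\[
  \zeta=\varphi_1\zeta_1+\varphi_2\zeta_2
   +(1-\varphi_1-\varphi_2)\cF(\gamma_{b,\theta})+j_{b,\theta}(v_3),
\]
with $j:V_3\to C^0(\mathcal E)$ as in \eqref{eq:standard-model}. This is
a model with $V=V_1\oplus V_2\oplus V_3$, and it contains the two given
models as slices. The two restriction maps from $H^*(B\times S^1)$ to
$H^*(B)$ agree, which proves independence. For naturality, observe that
the pull-back of a model to $B'$ is the slice of the product model over
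$B'\times B$ along the graph of the map.
\end{proof}

When $B$ is a point we write
\[
    Z(\fX)=\sum_{\ell\ge0}q^\ell Z_\ell\;\in\;1+q\,\Q[t,t^{-1}][[q]].
\]
A product of regular models is a regular model for the disjoint union.
So
\begin{equation}\label{eq:multiplicative}
        Z(\fX\amalg\fX')=Z(\fX)\,Z(\fX').
\end{equation}

\section{An excision theorem for bubbles}

\subsection{The setup}

Let $Y$ be a closed oriented $3$-manifold. Let $P$ and $P'$ be compact
oriented $4$-manifolds with boundary $Y$, and let $Q$ and $Q'$ have
boundary $-Y$. Suppose that each carries a spin$^c$ structure and two
line bundles, and that these are identified along $Y$. Gluing produces
four data.

\begin{theorem}\label{thm:excision}
In this situation,
\[
   Z(P\cup Q)\,Z(P'\cup Q')=Z(P\cup Q')\,Z(P'\cup Q).
\]
\end{theorem}

We record the consequence that we need before giving the proof.

\begin{corollary}\label{cor:universal}
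There are universal series $a_1,\dots,a_8\in q\,\Q[t,t^{-1}][[q]]$ such
that, for every datum,
\[
  \log Z(\fX)=a_1\chi+a_2\sigma+a_3K^2+a_4K\cdot L+a_5L^2
   +a_6K\cdot h+a_7L\cdot h+a_8h^2 .
\]
\end{corollary}

\begin{proof}
By \eqref{eq:multiplicative}, $f=\log Z$ is additive. Suppose that
$\fX'$ is obtained from $\fX$ by attaching a $5$-dimensional handle of
index $i$ over which the data extend. Apply the theorem with
$P=S^{i-1}\times D^{5-i}$ and $P'=D^i\times S^{4-i}$, taking $Q$ to be
the rest of $X$ and $Q'=-P'$. The data are trivial on the handle, so
$f(\fX')-f(\fX)$ is a constant $c_i$ depending only on $i$. Cancelling
pairs of handles show that $c_i=(-1)^ic_0$. The Euler characteristic
changes by $2(-1)^i$. Hence $f-c_0\chi/2$ is a homomorphism from
$\Omega_4^{\mathrm{spin}^c}(\CP^\infty\times\CP^\infty)$ to a rational
vector space. Any such homomorphism is a linear combination of the seven
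remaining characteristic numbers.
\end{proof}

\subsection{Proof of the excision theorem}

Let $X$ be the disjoint union of two copies of $P\cup Q$ and two copies
of $P'\cup Q'$. It contains a neck
$Y\times[0,1]\times\{1,2,3,4\}$ with four sheets. Cutting the neck and
regluing by the permutation $\varpi=(12)(34)$ gives a manifold $X'$
consisting of two copies of $P\cup Q'$ and two of $P'\cup Q$. A power
series with constant term $1$ has a unique square root with constant
term $1$. So it is enough to prove that $Z_\ell(X)=Z_\ell(X')$ for each
$\ell$.

Put $N=\ell+1$, and choose $N$ disjoint closed subintervals in the
interior of $[0,1]$. Let $O_1,\dots,O_N$ be the corresponding parts of
the neck. For $\theta\in\{0,1\}^N$, let $X_\theta$ be obtained by
regluing with $\varpi$ at each $O_i$ for which $\theta_i=1$. Since
$\varpi^2=1$, this is $X$ or $X'$ according to the parity of
$|\theta|=\sum\theta_i$. The theorem will therefore follow from the
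identity
\begin{equation}\label{eq:finite-type}
        \sum_{\theta\in\{0,1\}^N}(-1)^{|\theta|}Z_\ell(X_\theta)=0 .
\end{equation}

\subparagraph{Step 1: equations for intermediate $\theta$.}
Choose a background $\gamma_0$ which is the same on the four sheets and
has zero spinor. Let $\hat X$ be obtained by cutting $X$ at each $O_i$,
with an overlap. Thus $O_i$ appears twice in $\hat X$: as a collar
$O_i^-$ of the piece on its left, and as a collar $O_i^+$ of the piece
on its right.

On a region where $g\ne0$, there is a unique gauge in which $\hat g$ is
a positive scalar. In this gauge a configuration is a section
$u=(a,\Phi,\log|g|)$ of a fixed vector bundle, where $a$ is the
difference between $A$ and the background connection. We write $\flat$
for the operation of passing to this gauge and dividing the third
component of an equation by $|g|$. Then
\[
   \cF^\flat(u)=\mathcal Du+\mathcal Q(u),\qquad
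   \mathcal Du=\bigl(d^+a,\;D\Phi,\;(\Delta\log|g|+d^*a)e_1\bigr).
\]
The operator $\mathcal D$ is linear and elliptic. The term $\mathcal Q$
is a smooth pointwise function of $u$ and $d\log|g|$.

On $O_i$ we regard $u$ as a vector with four components, one for each
sheet. For $s\in[0,1]$, let $R_s\in SO(4)$ be the identity on the
$\varpi$-invariant plane and the rotation through $\pi s$ on its
orthogonal complement. Then $R_0=1$ and $R_1=\varpi$, and $R_s$ commutes
with $\mathcal D$.

A configuration for $\theta\in[0,1]^N$ is a configuration on $\hat X$
with a matching condition for each $i$. If $\theta_i$ is $0$ or $1$, its
restrictions to $O_i^\pm$ are identified by $1$ or by $\varpi$
respectively. If $0<\theta_i<1$, we require that $g\ne0$ on $O_i^\pm$
and that
\[
        u_+=R_{\theta_i}u_- .
\]
These conditions fit together at the endpoints, wherever $g\ne0$ on
$O_i^\pm$. The level is defined using the trivialization $\hat g$ on the
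overlaps with $0<\theta_i<1$.

We compute $o(\gamma)$ on $\hat X$, and we let $\zeta(\theta,v,o)$ take
values in continuous sections over $\hat X$. Put
$\cG=\cF-\hat g\cdot\zeta$. Away from the overlaps the equation is
$\cG=0$. On $O_i$ it is
\begin{equation}\label{eq:neck}
   \varphi\,\cG^\flat(u_-)+(1-\varphi)\,R_{\theta_i}^{-1}\cG^\flat(u_+)=0,
\end{equation}
where $\varphi$ is a cut-off function equal to $1$ near the left end of
$O_i$ and $0$ near the right end. This is a semilinear elliptic equation
for $u_-$, with principal part $\mathcal D$. When $\theta_i$ is $0$ or
$1$, it reads
\[
   \cF(\gamma)=\hat g\cdot
   \bigl(\varphi\zeta_-+(1-\varphi)R_{\theta_i}^{-1}\zeta_+\bigr),
\]
which makes sense whether or not $g$ vanishes. Choose $\zeta$ as in
\eqref{eq:standard-model}, with surjective linearization at $\gamma_0$
for every $\theta$. At each vertex of the cube we then have a model for
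$X_\theta$.

\subparagraph{Step 2: the moduli space.}
Choose functions $\psi_i$ with values in $[0,1]$ and disjoint supports,
such that $\psi_i=1$ near $O_i$. For an ideal solution with bubble
points $x_j$, put
\[
   e_i=\frac1{8\pi^2}\int\psi_i\bigl(|F_A|^2-|F_{A_0}|^2\bigr)
        +\sum_j\psi_i(x_j).
\]
Here $A_0$ is the background connection, and the two copies of the
overlap are weighted by $\varphi$ and $1-\varphi$. The function $e_i$ is
continuous, and it is smooth on strata. Fix
$\epsilon_i\in(\frac14,\frac34)$. Let $\cN$ be the space of pairs
consisting of a point $\theta$ of the cube and an ideal solution of
total level $\ell$, subject to
\begin{equation}\label{eq:constraint}
        e_i\le\epsilon_i\quad\text{whenever }0<\theta_i<1 .
\end{equation}
As before we work near the ideal solutions whose underlying
configuration is $\gamma_0$. Let $F\subset\cN$ be the set of points
whose underlying solution has level $0$ and is fixed by $T$. We may
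suppose that the integral term in $e_i$ is less than $\frac14$ in
absolute value on $F$. Two things follow for points of $F$.
\begin{enumerate}
\item[(i)] If $e_i\le\epsilon_i$, there is no bubble near $O_i$, and
$g\ne0$ there.
\item[(ii)] If $e_i\ge\epsilon_i$, the support of $\psi_i$ contains a
bubble. Since $N>\ell$, this cannot happen for every $i$.
\end{enumerate}
By (ii), after shrinking $\cN$ it has no point at which
$e_i\ge\epsilon_i$ for all $i$.

We check that $\cN$ is locally compact near a point of $F$. If
$e_i>\epsilon_i$ at that point, then $\theta_i$ is locally constant and
the equation near $O_i$ is that of a model. Otherwise, by (i), the point
has a neighborhood in which $u$ is defined and is bounded in norm on a
set slightly larger than $O_i$. Interior estimates for \eqref{eq:neck}
give compactness on $O_i$. Elsewhere the proof of
Lemma~\ref{lem:compact} applies, because its estimates are local and the
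overlaps contribute bounded terms to the Chern--Weil formula.

The proofs of Lemmas~\ref{lem:free} and~\ref{lem:transverse} apply
without change. So $F$ is the fixed set of $\cN$, and we can arrange
that the solutions over every face of the cube are regular. By Sard's
theorem we can also choose the $\epsilon_i$ so that every collection of
the conditions $e_i=\epsilon_i$ is transverse on every stratum.

\subparagraph{Step 3: orientations.}
Orient the level-$0$ moduli spaces $M_0(\theta)$ continuously over the
cube. This orients $M_\ell$ at each vertex. We claim that these
orientations extend over the faces.

Fix a face. Consider the configurations with $g\ne0$ on those overlaps
whose parameters vary on that face. Up to homotopy they form a product
over the face. So the determinant line is orientable, as it is over a
vertex. The components are distinguished by the relative Chern numbers
of the pieces. Each component therefore contains a family of
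configurations which is independent of $\theta$ and equal to $\gamma_0$
outside some balls disjoint from the overlaps. Along this family, linear
excision identifies the determinant line with that of $\gamma_0$,
tensored with fixed determinant lines from $S^4$. The identification is
continuous in $\theta$, and at the vertices it is the rule of adding
instantons. This proves the claim.

\subparagraph{Step 4: the count.}
By \eqref{eq:constraint}, the functions $(\theta_i,e_i)$ define a map
from $\cN$ to $G=G_1\times\dots\times G_N$, where
\[
   G_i=\bigl(\{0,1\}\times\R\bigr)\cup
       \bigl([0,1]\times(-\infty,\epsilon_i]\bigr).
\]
Divide $G_i$ into cells: two points at height $\epsilon_i$, four
half-lines, one horizontal segment and one half-strip. The two vertical
lines $\lambda_0$ and $\lambda_1$ are Borel--Moore cycles. The
half-strip is a homology from $\lambda_0-\lambda_1$ to a cellular cycle
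$\nu$ supported where $e_i\ge\epsilon_i$. So in $G$ there is a cellular
homology
\begin{equation}\label{eq:homology}
   (\lambda_0-\lambda_1)\times\dots\times(\lambda_0-\lambda_1)
   \;\sim\;\nu\times\dots\times\nu .
\end{equation}

Stratify $\cN$ by the cell of $G$, the level, and the stratum of the
symmetric product. The union $\cN_d$ of the strata of dimension at most
$d$ is closed. The groups
$H_d^{\mathrm{BM}}(\cN_d\setminus\cN_{d-1})$ form a chain complex. As
with cellular chains, a cycle in this complex defines a class in
$H_*^{\mathrm{BM}}(\cN)$, and a boundary defines zero.

Assign to each cell of $G$ the oriented manifold of solutions of level
$\ell$ which lie over it. In the closure of this manifold, solutions of
lower level have codimension at least $2$. Along the solutions of level
$\ell$ over a facet of the cell, the closure is a manifold with
boundary. So our assignment is a chain map. The same holds for
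$\cN\times_TS^{2m+1}$.

The right-hand side of \eqref{eq:homology} has empty preimage. We
conclude that
\[
        \sum_\theta(-1)^{|\theta|}\,[\bar M_\ell(X_\theta)]=0
\]
in the equivariant Borel--Moore homology of $\cN$.

It remains to choose a cohomology class. The spaces $M_0(\theta)^T$ form
a disk bundle over the cube; let $\beta$ be its Thom class. The pull-back
of $\beta$ to $F$ has compact support. The bundle $H$ is the same on the
four sheets, so the classes $h_\ell$ for the various $X_\theta$ are
restrictions of one class on $F$. Evaluating $\beta e^{h_\ell}$ on the
relation above gives
\[
    \sum_\theta(-1)^{|\theta|}Z_\ell(X_\theta)\int_{M_0(\theta)}\beta=0 .
\]
The last integral is a power of $t$ which does not depend on $\theta$.
This proves \eqref{eq:finite-type}, and with it
Theorem~\ref{thm:excision}.\qed

\section{Witten's formula}

\subsection{Statement of the result}

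We write $[\,\cdot\,]_d$ for the part of a power series which has degree
$d$ in $h$.

\begin{theorem}\label{thm:Witten}
Let $X$ be a closed, connected, oriented $4$-manifold with $b_+\ge2$ and
$\chi_h\in\Z$. Suppose that $X$ has simple type and that
$c=\chi_h-c_1^2\le3$. Then for all $w$, all
$\delta\equiv-w^2-3\chi_h\pmod4$ and all $m$ with $0\le2m\le\delta$,
\[
   D^w_X(h^{\delta-2m}x^m)=\pm\,2^{2-c+m}\,(\delta-2m)!\,
   \bigl[e^{h^2/2}S^w_X(h)\bigr]_{\delta-2m}.
\]
The sign does not depend on $w$, $\delta$ or $m$.
\end{theorem}

Until section~\ref{subsec:proof-Witten} we suppose that $w$ is good,
that $\delta\ge0$ and $n>0$, and that $h=c_1(H)$ is integral. We work
with the space $\bar\cM$ of Proposition~\ref{prop:FL}.

\subsection{The class $\mu(h)$}

Over $M_\s\times X$ the universal $SO(3)$ bundle is
$\R\oplus\mathbb L$, where $\mathbb L$ restricts on $X$ to
$L=L_2\otimes L_1^{-1}$. Note that $L=\Lambda-K$ in cohomology. Put
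\[
        \mu_\s=-\tfrac14\bigl(c_1(\mathbb L)+t\bigr)^2/h .
\]

\begin{lemma}\label{lem:mu}
There is a class $\mu\in H^2_T(\bar\cM)$ with the following properties.
If $\Sigma$ represents $h$, then $\mu=-\frac14p_1/[\Sigma]$ on the open
set where no bubble lies on $\Sigma$. On $F_\s$ we have
$\mu=\mu_\s+h_\ell$.
\end{lemma}

\begin{proof}
Let $\nu$ be the Chern--Weil measure of $-p_1$ for an ideal connection.
It has an atom of mass $4$ at each bubble, and it is weakly continuous
on $\bar\cM$. Let $s$ be a transverse section of $H$ with zero set
$\Sigma_s$. Where no bubble lies on $\Sigma_s$, we have the
Chern--Simons line bundle $\mathcal L_s$, with first Chern class
$-p_1/[\Sigma_s]$; see \cite{Freed}. A $3$-chain $C$ from $\Sigma_s$ to
$\Sigma_{s'}$ which misses the bubbles gives an isomorphism
$\mathit{cs}(C):\mathcal L_s\to\mathcal L_{s'}$. This is multiplicative
in $C$, and for the boundary of a $4$-chain $U$ it is
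$\exp(2\pi i\,\nu(U))$.

Let $\phi=\arg(s'/s)/2\pi$. Let $C_a$ be the level set of $\phi$ at a
regular value $a$, chosen to miss the bubbles, and let $\phi_a$ be the
lift of $\phi$ with values in $[a,a+1)$. With the appropriate sign, the
isomorphism
\[
   \mathit{cs}(C_a)\,\exp\Bigl(\pm2\pi i\int\phi_a\,d\nu\Bigr)
\]
does not depend on $a$. It is continuous on $\bar\cM$, because $\phi_a$
is continuous at the bubbles. For three sections in general position
these isomorphisms satisfy the cocycle condition. Indeed, the
alternating sum of the three lifts is an integer-valued function, which
is a $4$-chain whose boundary is the alternating sum of the three level
sets.

So the $\mathcal L_s$ patch to form an equivariant line bundle, and we
let $4\mu$ be its first Chern class. On $F_\s$ each atom contributes a
factor which is the fourth power of a transition function for $H$. This
gives the last assertion.
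\end{proof}

\subsection{The residues}

We apply Lemma~\ref{lem:integration}(1) to the class
$\alpha=t^{n-1}\mu^\delta$ on $\bar\cM$. It says that the residues of
$\alpha$ at the components of the fixed set add up to zero.

\begin{lemma}\label{lem:res-asd}
The residue at $\bar M^{\mathrm{asd}}$ is $2^{n-1}D^w_X(h^\delta)$.
\end{lemma}

\begin{proof}
Choose $\delta$ surfaces representing $h$, in general position, and
generic divisors for them as in the definition of $D^w_X$. These lift
$\mu^\delta|_{\bar M^{\mathrm{asd}}}$ to a sum of point classes,
supported at finitely many regular points of the top stratum. The signed
number of these points is $D^w_X(h^\delta)$.

Near such a point, the Kuranishi model presents $\bar\cM/T$ as the
quotient by $U(1)$ of the zero set of an equivariant map
$\R^{2\delta}\times\C^{n+r}\to\C^r$. This map is transverse away from
the fixed set. If $\eta$ is the hyperplane class of $\CP^{n+r-1}$, then
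$t=2\eta$. So the local residue is
$\int_{\CP^{n+r-1}}\eta^r(2\eta)^{n-1}=2^{n-1}$.
\end{proof}

Now fix $\s$ and put $B=M_\s$. For $b\in B$, tensor $E$ with the inverse
of the line bundle $L_1$ belonging to $b$, and tensor $W$ with $L_1$.
The solutions in $B$ become a background for the datum $(X,\s,L,H)$. The
bundle $\cU$ is the universal line bundle, and $\cF(\gamma_b)=0$.

\begin{lemma}\label{lem:slice}
A neighborhood of $F_\s$ in $\bar\cM$ is cut out from the space
$\bar M_\ell$ of a regular model by finitely many smooth equivariant
conditions on $(b,v,o)$. These conditions are transverse on each stratum
away from the fixed set.
\end{lemma}

\begin{proof}
We assign a point $b$ and a section $g$ to each ideal monopole
$(A,\Phi)$ near $F_\s$.

The hermitian pairings of $(\Phi,\Phi)$ and $(\nabla_A\Phi,\Phi)$ do not
involve $b$ or $g$. They determine a Seiberg--Witten solution up to
gauge on the set where $\Phi_b\ne0$. This set is connected and dense and
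carries $\pi_1(X)$, because its complement has Hausdorff dimension at
most $2$ \cite{Bar}. So they determine the solution on all of $X$. The
same argument applies to first-order deformations. These pairings
therefore embed $B$ in a Hilbert space. Let $r$ be a smooth retraction
of a neighborhood onto $B$, and put $b=r(A,\Phi)$.

Next consider $\nabla_A^*\nabla_A$ acting on sections of $E$. At
$\gamma_b$ its kernel is $\C e_1$, because $L$ is odd on a sphere and so
is non-trivial. Suppose that $(A,\Phi)$ tends to a point of $F_\s$.
Cutting off $e_1$ near the bubbles shows that the first eigenvalue tends
to $0$. Normalized eigensections with bounded eigenvalue are uniformly
bounded, as in Lemma~\ref{lem:compact}, so they subconverge in $L^2$.
Hence the second eigenvalue stays away from $0$, and the first
eigenspace tends to $\C e_1$. Near $F_\s$ there is therefore a unique
pair $(g,\lambda)$, with $\lambda\in\C$ small, such that
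\begin{equation}\label{eq:eigen}
   \nabla_A^*\nabla_Ag=\lambda g,\qquad
   \langle\Phi,\Phi_b\otimes g\rangle_{L^2}=\|\Phi_b\|_{L^2}^2 .
\end{equation}
It is a non-degenerate solution of \eqref{eq:eigen}, and it depends
continuously and equivariantly on the ideal monopole.

Take the model with $V=\C\oplus V'$, where $T$ acts trivially on $\C$,
and with
\[
        \zeta=(0,0,\lambda e_1)+j_b(v').
\]
Impose the conditions $v'=0$ and $b=r(o)$, together with the second
equation of \eqref{eq:eigen}. By what we have just shown, the result is
a neighborhood of $F_\s$ in $\bar\cM$. The constrained equations are
regular away from the fixed set, by Proposition~\ref{prop:FL}. So
Lemma~\ref{lem:transverse} makes the model regular without changing the
constrained equations, and the conditions are then transverse.
\end{proof}

\begin{lemma}\label{lem:res-SW}
Suppose that $X$ has simple type. If $\dim M_\s>0$, the residue at
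$F_\s$ is zero. If $\dim M_\s=0$, it is
\[
   (-1)^{(w-L)^2/4}\,(\#M_\s)\;\delta!\,
   \bigl[e^{-L\cdot h/2}\,Z_\ell(X,\s,L,H)|_{t=1}\bigr]_\delta .
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be the Thom class of the conditions in
Lemma~\ref{lem:slice}. On $F_\ell$ it is pulled back from $M_0^T$. The
orientations determined by $w$ and by $L$ differ by
$(-1)^{(w-L)^2/4}$. Up to this sign, parts (2) and (3) of
Lemma~\ref{lem:integration} show that the residue is the coefficient of
$t^{-1}$ in
\[
  \int_{\bar M_\ell}t^{n-1}(\mu_\s+h_\ell)^\delta\,\Theta
  =\delta!\int_{M_0}t^{n-1}\bigl[e^{\mu_\s}Z_\ell\bigr]_\delta\,\Theta
  =\delta!\int_{M_\s}
   \frac{t^{n-1}\bigl[e^{\mu_\s}Z_\ell\bigr]_\delta}{e_T(I)} .
\]
The first equality is Definition~\ref{def:Z}. The second is ordinary
localization on the manifold $M_0$. Here we use the fact that the
conditions of weight $0$ cut $M_\s$ out of $M_0^T$ transversely. The
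virtual bundle $I$ is the normal bundle of $M_0^T$ minus the weight-$1$
part of $V'$. It is thus the index bundle of the weight-$1$ part of the
linearized equations.

The bundles $\mathbb L$ and $I$ are pulled back from
$\Jac(X)\times\CP^{k}$, for large $k$. By
Proposition~\ref{prop:independence}, so is $Z_\ell$. The integral
therefore vanishes if $\dim M_\s>0$. If $M_\s$ is finite, then
$\mu_\s=-\frac12t\,L\cdot h$ and $e_T(I)$ is a power of $t$. The
integral is homogeneous of degree $-1$ in $t$, so we may set $t=1$.
\end{proof}

The sign can be rewritten. Both $w-\Lambda$ and $K$ are characteristic,
so their squares are congruent to $\sigma$ modulo $8$. Also
$w\cdot\Lambda$ is even. It follows that
\[
   \tfrac14(w-L)^2\equiv\tfrac12(w^2+w\cdot K)
        +\tfrac12(\Lambda^2-\Lambda\cdot K)\pmod2 .
\]
Adding up the residues, we obtain the following. It has the shape of the
cobordism formula of \cite{FL-memoir}.

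\begin{proposition}\label{prop:cobordism}
If $X$ has simple type, $w$ is good and $n>0$, then
\[
  D^w_X(h^\delta)=-2^{1-n}\delta!\sum_K
   (-1)^{(w^2+w\cdot K+\Lambda^2-\Lambda\cdot K)/2}\,\SW(K)
   \bigl[e^{-L\cdot h/2}Z_\ell|_{t=1}\bigr]_\delta .
\]
Here $L=\Lambda-K$ and $\ell=\kappa+L^2/4$, and $Z_\ell$ is given by
Corollary~\ref{cor:universal}. Terms with $\ell<0$ are omitted.\qed
\end{proposition}

Other orientation conventions would multiply the right-hand side by a
sign depending only on $X$, or by $(-1)^\delta$. Neither affects what
follows.

\subsection{Proof of Theorem~\ref{thm:Witten}}\label{subsec:proof-Witten}

Put $k=K\cdot\Lambda$ and $y=\Lambda^2+4\chi_h$. A basic class has
$K^2=\chi_h-c$, so
\[
        4n=y+c-\delta,\qquad 4\ell=\delta+y-2k-c .
\]
Neither expression involves $\chi_h$, and nor does the sign
$(-1)^{(\Lambda^2-k)/2}$. On the other hand, for fixed $c$, $k$ and $y$,
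the numbers $\chi$, $\sigma$, $K^2$, $K\cdot L$ and $L^2$ are affine
functions of $\chi_h$. By Corollary~\ref{cor:universal}, $Z_\ell$ is
therefore a \emph{polynomial} in $\chi_h$.

Now let $w$ be arbitrary. Blow up at $m+1$ points, replace $w$ by
$w+e_0+\dots+e_m$, and keep $\Lambda$. Both $\delta$ and $c$ increase by
$m+1$, so $n$ is unchanged. Apply Proposition~\ref{prop:cobordism} to
the class $h+\sum s_ie_i$, and take the coefficient of
$s_0s_1^3\cdots s_m^3$. By \eqref{eq:blowup} and the Seiberg--Witten
blow-up formula, we obtain universal polynomials $p_{\delta,m,c,k,y}$ in
four variables such that
\begin{equation}\label{eq:p}
  D^w_X(h^{\delta-2m}x^m)=\sum_K(-1)^{(w^2+w\cdot K)/2}\,\SW(K)\;
   p_{\delta,m,c,K\cdot\Lambda,y}(\chi_h,K\cdot h,\Lambda\cdot h,h^2).
\end{equation}
This holds for every $X$ of simple type, provided that $\Lambda-w$ is
characteristic and $y+c>\delta$.

Suppose first that $c=3$, and write $p_k$ for $p_{\delta,m,3,k,y}$.
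Since $\delta\equiv w^2+\chi_h\pmod2$, the factors multiplying $p$ for
$K$ and for $-K$ differ by $(-1)^\delta$. A class $\Lambda$ with $y$ as
large as we please exists, because $b_+>0$. So it is enough to prove the
identity
\begin{multline}\label{eq:identity}
  p_k(\chi_h,\xi,\eta,\omega)+(-1)^\delta p_{-k}(\chi_h,-\xi,\eta,\omega)\\
  =\pm\,2^{m-1}(\delta-2m)!\,
  \bigl[e^{\omega/2}\bigl(e^\xi+(-1)^\delta e^{-\xi}\bigr)\bigr]_{\delta-2m},
\end{multline}
in which $\xi$ and $\eta$ have degree $1$ and $\omega$ has degree $2$.
We need it whenever
\[
    y+3>\delta,\qquad k\equiv y\pmod2,\qquad \delta+y-2k\equiv3\pmod4 .
\]

For each $j\ge4$, Fintushel and Stern constructed a manifold $Y(j)$ by
rationally blowing down the elliptic surface $E(j)$. It has $b_1=0$,
$\chi_h=j$ and $c=3$. It has simple type, with basic classes $\pm K$ and
$\SW(K)=\pm1$, and it satisfies Witten's formula. See
\cite[sections~7 and~8]{FS-rational}, and also
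\cite[section~4]{FL-many}.

Take $j-3$ square-free. Then $K$ is primitive, because $K^2=j-3$. Its
orthogonal complement is an indefinite even lattice of large rank with
cyclic discriminant group. So it contains a hyperbolic plane
\cite[Corollary~1.13.5]{Nikulin}, with standard basis $f_1,f_2$. Choose
$\Lambda_0$ orthogonal to this plane with $K\cdot\Lambda_0=k$. For a
suitable integer $i$, the class $\Lambda=\Lambda_0+f_1+if_2$ has square
$y-4j$. The functions $K\cdot h$, $\Lambda\cdot h$ and $h^2$ are
algebraically independent. Comparing \eqref{eq:p}, for $w=\Lambda+K$,
with Witten's formula for $Y(j)$, we obtain \eqref{eq:identity} at
$\chi_h=j$, with a sign depending only on $j$.

The same sign occurs for infinitely many $j$. Since the left-hand side
of \eqref{eq:identity} is a polynomial in $\chi_h$, the identity holds
for every $\chi_h$, including negative values. This proves the theorem
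when $c=3$.

If $c<3$, blow up $3-c$ times. For $w$ and $h$ coming from $X$, the
Donaldson invariants are unchanged, by \eqref{eq:blowup}, while $S^w$ is
multiplied by $2^{3-c}$. The general case follows.\qed

\section{Geography and flat connections}\label{sec:geography}

\subsection{A vanishing theorem}

There are no instantons of negative charge. So by \eqref{eq:charge},
\begin{equation}\label{eq:energy}
   D^w_X(h^{\delta-2m}x^m)=0\qquad\text{if }\delta<-3\chi_h .
\end{equation}
This remains true when the invariant is defined by blowing up. In that
case the charge on $\tilde X$ is $\kappa+\frac14\le0$, and there are no
flat connections.

\begin{theorem}\label{thm:vanishing}
Let $X$ be as in Theorem~\ref{thm:Witten}. Then, for every $w$, the
function $S^w_X$ vanishes at $h=0$ to order at least $-3\chi_h-2$. In
particular, if $X$ has a basic class, then it has at least $-3\chi_h-1$
of them.
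\end{theorem}

\begin{proof}
Suppose that the first non-zero term of $S_X^w$ has degree $d$. Since
$S^w_X(-h)=(-1)^{w^2+\chi_h}S^w_X(h)$, we have
$d\equiv w^2+\chi_h\pmod2$. So for $m=0$ or $m=1$, the number
$\delta=d+2m$ is congruent to $-w^2-3\chi_h$ modulo $4$. By
Theorem~\ref{thm:Witten}, the polynomial $D^w_X(h^dx^m)$ is non-zero.
Then \eqref{eq:energy} gives $d+2\ge-3\chi_h$. For the last assertion,
a non-trivial sum of $r$ exponentials vanishes to order at most $r-1$.
\end{proof}

\subsection{Symplectic manifolds}

Let $(X,\omega)$ be a closed, connected, minimal symplectic $4$-manifold
with $b_+\ge2$. We recall some results of Taubes
\cite{Taubes-constraints,Taubes-curves}. We have $K_X^2\ge0$ and
$\SW(K_X)=\pm1$. If a spin$^c$ structure with Chern class $K_X-2E$ has
any non-zero invariant, then $E$ and $K_X-E$ are both represented by
$J$-holomorphic curves, possibly empty. In particular
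\begin{equation}\label{eq:Taubes}
        0\le E\cdot[\omega]\le K_X\cdot[\omega],
\end{equation}
and $E\cdot[\omega]=0$ only if $E=0$. For generic $J$, a minimal
manifold contains no curve of negative square. The dimension
$-E\cdot(K_X-E)$ of the moduli space is therefore at most $0$. So $X$
has simple type in our sense. If $\chi_h\le0$ then $c\le0$, and
Theorem~\ref{thm:Witten} applies.

\begin{theorem}\label{thm:Castelnuovo}
Let $(X,\omega)$ be a closed, connected, minimal symplectic $4$-manifold
with $b_+\ge2$.
\begin{enumerate}
\item Suppose either that the only basic classes are $\pm K_X$, or that
no other basic class is congruent to $K_X$ modulo $4$. Then
\[
        \chi+\sigma\ge0,\qquad\text{that is,}\qquad b_1\le b_++1 .
\]
\item If $[\omega]$ is integral, then without further hypotheses
\[
        b_1\le b_++1+\tfrac13\bigl(K_X\cdot[\omega]+4\bigr).
\]
\end{enumerate}
\end{theorem}

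\begin{proof}
We may suppose that $\chi_h<0$. Let $w$ run over the classes of
$H^2(X;\Z)/\text{torsion}$ modulo $2$. Orthogonality of characters gives
\[
   \sum_w(-1)^{(w^2+w\cdot K_X)/2}S^w_X(0)
   =2^{b_2}\sum_{K\equiv K_X\ (\mathrm{mod}\ 4)}\SW(K).
\]
Under the second hypothesis of (1), the right-hand side is non-zero. So
$S_X^w(0)\ne0$ for some $w$. This contradicts
Theorem~\ref{thm:vanishing}, since $-3\chi_h-2\ge1$.

Suppose that the basic classes are $\pm K_X$. We have already dealt with
this case unless $K_X$ is non-zero and divisible by $2$. If it is, then
the intersection form is even, and
\[
        S^w_X(h)=\pm\bigl(e^{K_X\cdot h}+(-1)^{\chi_h}e^{-K_X\cdot h}\bigr)
\]
for every $w$. Theorem~\ref{thm:vanishing} leaves only the possibility
$\chi_h=-1$. Choose classes $u$ and $v$ with $u\cdot v=1$. One of $u$,
$v$ and $u+v$ has square congruent to $2$ modulo $4$; call it $w$. Then
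$\delta=1$ is allowed, and $D^w_X(h)$ is non-zero by
Theorem~\ref{thm:Witten}. This contradicts \eqref{eq:energy}.

For (2), consider
\[
        f(z)=\sum_E\SW(K_X-2E)\,z^{E\cdot[\omega]} .
\]
By \eqref{eq:Taubes} this is a polynomial of degree at most
$K_X\cdot[\omega]$, with $f(0)=\pm1$. Restrict $S_X^w$ to the line
$h=s[\omega]$. Up to a nowhere-zero factor, the result is $f(e^{-2s})$
when $w=0$ and $f(-e^{-2s})$ when $w=[\omega]$. So $f$ vanishes to order
at least $-3\chi_h-2$ at both $1$ and $-1$. Hence
$-6\chi_h-4\le K_X\cdot[\omega]$, which is the stated inequality.
\end{proof}

\begin{remark}
If $K_X^2=0$, then $\chi=12\chi_h$ and $\sigma=-8\chi_h$. In this case
the first part of the theorem gives both Gompf's inequality $\chi\ge0$
and the Bogomolov--Miyaoka--Yau inequality, which here reads
$\sigma\le0$.
\end{remark}

\subsection{The case of equality}

\begin{theorem}\label{thm:flat}
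Let $X$ be as in Theorem~\ref{thm:Witten}, with $\chi_h=0$. If
$w^2\equiv0\pmod4$ and $S^w_X(0)\ne0$, then there is a representation
$\pi_1(X)\to SO(3)$ whose second Stiefel--Whitney class is $w$
modulo~$2$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:Witten} we have $D^w_X(1)\ne0$. So the moduli space
of charge $\frac14$ for the class $w+e$ on $\tilde X$ is non-empty for
generic metrics. Stretch the neck of the connected sum. In the limit we
obtain anti-self-dual connections on $X$ and on $\overline{\CP}{}^2$,
with Stiefel--Whitney classes $w$ and $e$, and with total charge at most
$\frac14$. The second has charge at least $\frac14$, so the first is
flat.
\end{proof}

\begin{corollary}
Let $X$ be a minimal symplectic $4$-manifold with $b_+\ge2$ and
$b_1=b_++1$, whose only basic classes are $\pm K_X$. Then every integral
class $w$ with $w^2\equiv0\pmod4$ reduces to the Stiefel--Whitney class
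of a flat $SO(3)$ bundle.
\end{corollary}

\begin{proof}
Here $w\cdot K_X$ is even. So $S^w_X(0)$ is $\pm2$, or $\pm1$ if
$K_X=0$.
\end{proof}

\subsection{Questions and conjectures}\label{subsec:questions}

The hypothesis on basic classes in Theorem~\ref{thm:Castelnuovo} appears
to be an artifact of the gauge group, and we expect the classical
inequality to hold in general.

\begin{conjecture}
A closed $4$-manifold of simple type with $b_+\ge2$ which has a basic
class satisfies $\chi+\sigma\ge0$.
\end{conjecture}

Our reason is heuristic. For the rank-$N$ invariants of
\cite{Kronheimer}, an invariant of degree $\delta$ counts instantons of
charge $(\delta+(N^2-1)\chi_h)/2N$. It would therefore be enough to find
non-zero invariants whose degree grows more slowly than $N^2$. The
formula predicted by Mari\~no and Moore \cite{MM} suggests that they
exist, but we have not proved this.

One can also ask for a version of Theorem~\ref{thm:excision} for
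$4$-manifolds with cylindrical ends. This might allow the instanton and
monopole Floer groups of \cite{KM-excision} to be compared directly,
together with their cobordism maps.

\end{document}
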